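\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,a4wide}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\bv}{\mathbf{v}}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Turing completeness of the gSQG equation]{Turing completeness of global classical solutions for the generalized SQG and Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the generalized surface quasi-geostrophic equation in the plane, including the SQG and Euler equations, can run any two-counter machine by means of global, smooth, compactly supported solutions. The solutions consist of a fixed finite number of vortices. They become asymptotically self-similar if and only if the machine halts. The proof shows more generally that whole families of flows on closed manifolds can be approximated by the large-time dynamics of such solutions.
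\end{abstract}

\maketitle

\section{Introduction and main results}

This paper concerns the large-time behaviour of smooth solutions of the generalized surface quasi-geostrophic (gSQG) equation
\begin{equation}\label{eq}
\partial_t\vartheta+\bv[\vartheta]\cdot\nabla\vartheta=0,\qquad \bv[\vartheta]=\nabla^\perp(-\Delta)^{-s}\vartheta\qquad\text{in }\R^2,
\end{equation}
where $0<s\le1$ and $(a_1,a_2)^\perp=(a_2,-a_1)$. The value $s=1/2$ gives the SQG equation \cite{CMT}, and $s=1$ gives the Euler equation \cite{MB}. For $s<1$ no general theory keeps a solution smooth, and global classical solutions have been constructed one family at a time.

Most known families move rigidly. Rotating solutions were found by Castro, C\'ordoba and G\'omez-Serrano \cite{CCG}, and travelling waves by Gravejat and Smets \cite{GrS}. Concentrated pairs and polygons were constructed in \cite{Ao,GGS} and by Cao, Qin, Zhan and Zou \cite{CQZZ}, whose paper is our starting point. Nonradial stationary solutions appear in \cite{CFG}. Castro, Faraco, Mengual and Solera \cite{CFMS} obtained non-rigid solutions that converge to a radial vortex. For the Euler equation, Zbarsky \cite{Zb} and D\'avila, del Pino, Musso and Parmeshwar \cite{D1,D2} constructed solutions that follow a self-similar spiral, or split into two pairs, for all positive times. In each of these examples the final state is simple. It is natural to ask which final states are possible, and whether they can be classified.

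A related question, raised by Moore \cite{Moo} and by Tao \cite{Tao}, is whether an ideal fluid can compute. Cardona, Miranda, Peralta-Salas and Presas \cite{CMPP} constructed a steady Euler flow on a Riemannian three-sphere with Turing complete particle paths. A Euclidean example of infinite energy is given in \cite{CMP2}. As for the evolution of the fluid itself, Torres de Lizaur \cite{Tor} showed that every flow on a closed manifold is approximated by Euler dynamics on some Riemannian manifold of high dimension, and Turing completeness in that setting was proved in \cite{CMP1}. These last two results adapt the manifold and its metric to the dynamics. Here we work in the flat plane, with no force and with compactly supported data.

We first describe the form of our solutions. Identify $\R^2$ with $\C$ and put $p=4-2s\in[2,4)$. After a constant change of time, $\bv[\vartheta]=\nabla^\perp G*\vartheta=K*\vartheta$, where
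\[
G(x)=\frac{|x|^{2-p}}{p-2}\quad(p>2),\qquad G(x)=-\log|x|\quad(p=2),\qquad K(x)=\frac{ix}{|x|^{p}}.
\]
Point vortices with circulations $\gamma_j$ move by $\dot X_j=F_j(X):=\sum_{l\ne j}\gamma_lK(X_j-X_l)$. If $X(t)=t^{1/p}Z(\tau)$ and $\tau=\log t$, this becomes
\begin{equation}\label{sim}
Z'=F(Z)-Z/p.
\end{equation}
Equilibria of \eqref{sim} modulo rotations are the self-similarly expanding configurations.

Fix any radial nonincreasing $\Theta\in C_c^\infty(B_1)$ with $\int\Theta=1$. Let $Y$ be a $C^r$ vector field on a closed manifold $M$, with flow $Y^\tau$. We say that $Y$ is \emph{realized} by \eqref{eq} if there are nonzero circulations $\gamma_1,\dots,\gamma_N$, constants $c,\alpha>0$, and a $C^{r+1}$ embedding $\iota$ of $M$ in the space of $N$-point configurations modulo rotations, with the following properties. The map $\iota$ conjugates the flow of $cY$ to the flow of \eqref{sim} on $\iota(M)$. Moreover, for every large $t_0$, there are solutions $\vartheta^m$ of \eqref{eq}, $m\in M$, and curves $X^m(t)$ such that:
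\begin{itemize}
\item[(a)] $\vartheta^m\in C^\infty(\R^2\times[t_0,\infty))$, and $m\mapsto\vartheta^m(t_0)$ is continuous into $C_c^\infty(\R^2)$;
\item[(b)] $\vartheta^m(t)$ is supported in $\bigcup_jB_2(X^m_j(t))$, and for every $k$
\[
\Big\|\vartheta^m(t)-\sum_{j=1}^N\gamma_j\Theta\big(\cdot-X^m_j(t)\big)\Big\|_{H^k}\le \frac{C_k}{t};
\]
\item[(c)] modulo rotations, $t^{-1/p}X^m(t)=\iota\big(Y^{c\log(t/t_0)}m\big)+O(t^{-\alpha})$.
\end{itemize}
The constants in (b) and (c) must be independent of $m$ and $t_0$.

A two-counter machine is a finite program acting on a pair of nonnegative integers $(a,b)$. Each instruction increases a counter, decreases a positive counter, tests a counter for zero, or halts. These machines simulate all Turing machines, and there is one for which the set of halting inputs is undecidable \cite{Min}. Our first main result is the following.

\begin{theorem}\label{thm1}
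Let $0<s\le1$, and let a two-counter machine be given. There is a $C^4$ vector field $Y$ on $S^3$ which is realized by \eqref{eq} and runs the machine in the following sense. To the instructions $q$ correspond zeros $m_q$ of $Y$, with disjoint neighbourhoods $U_q$. There are an open set $U\subset S^3$, a $C^4$ submersion $\xi:U\to\R$, an integer $n_0$ and $\varepsilon>0$ such that, for every input $(a,b)$, the open set
\[
U(a,b)=\big\{m\in U:\ \xi(m)>0,\ \ |\log\xi(m)+n_02^a3^b|<\varepsilon\big\}
\]
is nonempty, and for all $m\in U(a,b)$:
\begin{itemize}
\item[(i)] The orbit $Y^\tau m$ visits the sets $U_q$ in the order in which the machine executes its instructions on the input $(a,b)$.
\item[(ii)] If the machine halts, then $t^{-1/p}X^m(t)$ converges, modulo rotations, to the self-similar configuration $\iota(m_{\rm halt})$.
\item[(iii)] If the machine does not halt, then $t^{-1/p}X^m(t)$ has no limit modulo rotations, and for large $t_0$ it never enters a fixed neighbourhood of $\iota(m_{\rm halt})$.
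\end{itemize}
In particular, for one fixed finite list of circulations, the set of inputs whose solutions $\vartheta^m$ are asymptotically self-similar is undecidable.
\end{theorem}

The mechanism behind Theorem \ref{thm1} is destroyed by arbitrarily small perturbations, so it would not be enough to approximate single flows. We therefore approximate families. Let $P$ be a closed ball in some $\R^d$, possibly a point. A family $(V_\mu)_{\mu\in P}$ of smooth vector fields on $M$, continuous in $\mu$ for the $C^\infty$ topology, is \emph{admissible} if its zeros form a finite set independent of $\mu$, and near each zero $V_\mu(q)=B_\mu q$ in a fixed chart. Here $B_\mu$ is required to be self-adjoint for a fixed nondegenerate symmetric form $g_1$, which may be indefinite.

\begin{theorem}\label{thm2}
Let $0<s\le1$, $r\ge1$ and $\varepsilon>0$. Let $(V_\mu)_{\mu\in P}$ be an admissible family on a closed manifold $M$. Then there is a family $(Y_\mu)_{\mu\in P}$, continuous in $\mu$ for the $C^r$ topology, such that:
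\begin{itemize}
\item[(i)] $\|Y_\mu-V_\mu\|_{C^r}<\varepsilon$ for all $\mu\in P$;
\item[(ii)] every $Y_\mu$ is realized by \eqref{eq}.
\end{itemize}
\end{theorem}

\begin{remark}\label{rem}
A small perturbation makes the zeros of any vector field nondegenerate, with simple nonresonant eigenvalues. By Sternberg's theorem \cite{Ste} the field is then smoothly linearizable at its zeros. Its linear parts are self-adjoint for sums of the forms $dq^2$ on $\R$ and $\re d\zeta^2$ on $\C$, so it is admissible. Hence realized vector fields are dense. Horseshoes, hyperbolic attractors and Anosov flows of any dimension thus occur as final dynamics of SQG solutions which are bounded in every $H^k$.
\end{remark}

\begin{remark}
The dynamics takes place in the similarity variables, so it runs in the time $\log t$. The solutions are special: we claim nothing about open sets of initial data for \eqref{eq}. We give no bound on $N$. The circulations in Theorem \ref{thm1} come from Brouwer's theorem, and we do not prove that they are computable numbers.
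\end{remark}

In section \ref{S2} we construct invariant manifolds of \eqref{sim}. The use of successive invariant manifold reductions to realize vector fields is familiar from parabolic equations; see \cite{Pol}. In section \ref{S3} we replace the point vortices by smooth ones and prove Theorem \ref{thm2}. As in \cite{D1,D2}, we solve backwards from infinite time and use Arnold's quadratic form \cite{Ar,GS}. High-order expansions of vortex cores were used in \cite{Gal}. Theorem \ref{thm1} is proved in section \ref{S4}, by combining Shilnikov's passage near a saddle-focus \cite{Shi} with the arithmetic coding of counters of Minsky and Conway \cite{Min,Con}. Section \ref{S5} contains two auxiliary results.

\section{Construction of invariant manifolds for the point vortex system}\label{S2}

Fix $M$, $r$, $P$, an admissible family $V$, and an open neighbourhood $\cN$ of $V$ in the space of continuous maps from $P$ to $C^r$ vector fields. In this section a \emph{system} is a family of vector fields depending continuously on $\mu\in P$. Its coefficients, and our changes of coordinates, may depend continuously on $\mu$, and all estimates are uniform in $\mu$. We put
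\[
\sigma=p-1,\qquad \kk(x)=x|x|^{-p}\quad(x\in\R\setminus\{0\}).
\]

\subsection{The reduction principle}
A system $\mathcal F$ \emph{carries} $\cN$ if there are $c>0$, an integer $k$ and a compact set with the following property. For every system $\mathcal F'$ that is sufficiently $C^k$-close to $\mathcal F$ on this set, there are $Y\in\cN$ and $C^{r+1}$ embeddings $\iota_\mu$ of $M$ into the set such that $\mathcal F'_\mu\circ\iota_\mu=c\,D\iota_\mu Y_\mu$.

This is an open condition. It is unaffected by changes of coordinates and by multiplying $\mathcal F$ by a positive constant. So, to show that some member of a class carries $\cN$, it is enough to show this for a limit of members.

\begin{lemma}\label{red}
Consider a sequence of systems $x'=\epsilon_nf_n(x,y)$, $y'=g_n(x,y)$, where $\epsilon_n\downarrow0$, and $f_n\to f$, $g_n\to g$ in $C^\infty_{\rm loc}$. Suppose that $g(x,y_0(x))=0$ for a smooth $y_0$, and that $\partial_yg(x,y_0(x))$ has no imaginary eigenvalue. If $x'=f(x,y_0(x))$ carries $\cN$, then so does the $n$-th system for large $n$. The invariant manifolds stay in a compact set independent of $n$.
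\end{lemma}

\begin{proof}
Take $k$ and the compact set associated with the reduced system. By Lemma \ref{fen}(ii), the $n$-th system and all its sufficiently small $C^{k+2}$ perturbations have a locally invariant graph over a neighbourhood of this set, which is $C^k$-close to $y_0$. The vector field on the graph is $\epsilon_n$ times a $C^k$-small perturbation of $f(x,y_0(x))$.
\end{proof}

We call $y$ the fast variable. It may be the fibre variable of a vector bundle. The proof uses only finitely many derivatives, so it can be applied twice when there are three time scales.

\subsection{Gradients for indefinite metrics}
\begin{lemma}\label{grad}
Some system of the form $\tau_ju_j'=\partial_j\Psi(u)$, $u\in\R^n$, $\tau_j=\pm1$, carries $\cN$.
\end{lemma}

\begin{proof}
We use the following remark twice. If a one-form $\rho$ vanishes near the zeros of a vector field $W$, choose a one-form $\beta$ with $\beta(W)=1$ away from those zeros. Then the symmetric tensor
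\begin{equation}\label{corr}
g'=\beta\otimes\rho+\rho\otimes\beta-\rho(W)\,\beta\otimes\beta
\end{equation}
satisfies $g'(W,\cdot)=\rho$ and vanishes wherever $\rho$ does.

\emph{Step 1. A curved metric.} Let $\chi$ be a cutoff equal to one near the zeros of $V$ and supported in their charts, and put $\Psi_0=\frac12\chi\, g_1(Bq,q)$. By \eqref{corr} there is a symmetric tensor $g_0$ on $M$, equal to $g_1$ near the zeros, with $g_0(V,\cdot)=d\Psi_0$.

Write $(q,y)$ for points of $T^*M$, and take a connection which is the coordinate connection near the zeros. For a large constant $C$ define
\[
\hat g=g_0(dq,dq)+2\langle\nabla y,dq\rangle,\qquad
\Psi=\Psi_0+\langle y,V\rangle+\tfrac C2\chi\,g_1^{-1}(y,y).
\]
The form $\hat g$ is nondegenerate. Let $W$ have horizontal part $V+C\chi g_1^{-1}y$ and vertical part $\chi B^Ty-Cy$. Direct substitution shows that $\rho=d\Psi-\hat g(W,\cdot)$ vanishes on the zero section, and also over a neighbourhood of the zeros of $V$. For large $C$, the zeros of $W$ are those of $V$.

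With $g'$ from \eqref{corr}, the tensor $g=\hat g+g'$ is nondegenerate near the zero section, and $W$ is the $g$-gradient of $\Psi$. The zero section is invariant, has dynamics $V$, and attracts at rate $C-O(1)$. By Lemma \ref{fen}(i), $W$ carries $\cN$ when $C$ is large.

\emph{Step 2. A flat metric.} Embed a neighbourhood of the zero section in Euclidean space, and write $g=\sum g_{ij}(x)\,dx_idx_j$ with $g_{ij}=g_{ji}$. As in the algebraic step of isometric embedding theory \cite{Gro},
\[
g=\sum_idx_i\,d\Big(\sum_jg_{ij}x_j\Big)-\frac12\sum_{i,j}d(x_ix_j)\,dg_{ij}.
\]
The functions in this formula give an isometric embedding into a flat space with an indefinite scalar product $\langle\cdot,\cdot\rangle$.

Since $g$ is nondegenerate, nearby points are uniquely of the form $x+n$, with $x$ on the submanifold and $n$ orthogonal to it. The gradient of $\frac12\langle n,n\rangle$ is $n$. So the gradient system of $\frac12\langle n,n\rangle+\epsilon\Psi(x)$ has the form $x'=\epsilon f(x,n)$, $n'=n+O(\epsilon)$, with $f(x,0)=W$. Apply Lemma \ref{red}, extend the potential by a cutoff, and diagonalize the scalar product.
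\end{proof}

\subsection{Pair interactions}
From now on $b$ denotes a nonzero constant, independent of $\mu$, whose sign is prescribed in advance.

\begin{lemma}\label{pair}
Some system of the form
\begin{equation}\label{pairs}
\tau_ju_j'=b\tau_ju_j+\sum_{l\ne j}\phi_{jl}(u_j-u_l),\qquad \tau_j\neq0,
\end{equation}
where the $\phi_{jl}$ are polynomials of bounded degree and $\phi_{lj}(u)=-\phi_{jl}(-u)$, carries $\cN$.
\end{lemma}

\begin{proof}
Polynomials are spanned by powers of linear forms. So in Lemma \ref{grad} we may take $\Psi=\sum_af_a(w_a\cdot u)$, with fixed vectors $w_a$. For large $C$, the function $s_a(x)=f_a'(x)+Cx$ agrees with an increasing diffeomorphism of $\R$ on the relevant compact interval. Consider
\[
\tau_ju_j'=\sum_aw_{aj}(v_a-Cw_a\cdot u),\qquad \epsilon v_a'=w_a\cdot u-s_a^{-1}(v_a).
\]
The $v_a$ are fast, and the reduced system is the gradient system. Hence $\cN$ is carried by a system of the form
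\begin{equation}\label{net}
\tau_jv_j'=g_j(v_j)+\sum_{l\ne j}S_{jl}v_l,\qquad S_{jl}=S_{lj},\quad 1\le j\le n.
\end{equation}
We may take the $g_j$ to be polynomials.

Now add a particle with index $0$, and choose
\[
\phi_{jl}(u)=-S_{jl}u,\qquad \phi_{j0}(u)=g_j(u)+\Big(\sum_{l\ne j}S_{jl}-b\tau_j\Big)u\qquad(j,l\ge1).
\]
Put $v_j=u_j-u_0$. As $\tau_0\to\infty$, \eqref{pairs} converges to the product of \eqref{net} and $u_0'=bu_0$. For large $|b|$ the variable $u_0$ is fast, and Lemma \ref{red} applies.
\end{proof}

\subsection{Multipoles on a line}
For $\nu=(\nu_0,\dots,\nu_n)$ write
\[
\langle\nu,f\rangle_x=\sum_{i=0}^n\frac{\nu_i}{i!}f^{(i)}(x),\qquad \kk_\nu(x)=\langle\nu,\kk(x-\cdot)\rangle_0.
\]
For $x>0$ we have $\kk_\nu(x)=\sum_iA_i\nu_ix^{-\sigma-i}$, where $A_i=\sigma(\sigma+1)\cdots(\sigma+i-1)/i!>0$. Let $\cM_n$ be the class of systems
\begin{equation}\label{multi}
\nu_{j,0}\,x_j'=\langle\nu_j,U_j\rangle_{x_j},\qquad U_j(x)=bx+\sum_{l\ne j}\kk_{\nu_l}(x-x_l),
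\end{equation}
in which $\nu_{j,0}$ and $\nu_{j,n}$ vanish nowhere on $P$. A top moment which vanishes identically is allowed in the closure of $\cM_n$. Since $\kk$ is odd, the forces that two particles exert on each other are opposite.

\begin{lemma}\label{mult}
For some $n\geq1$, a member of $\cM_n$ carries $\cN$.
\end{lemma}

\begin{proof}
Take the system \eqref{pairs}, with degrees at most $m$. Fix points $a_0<a_1<\cdots$, and let $\eta\in[0,1]$. Write $\varphi_{jl}(x)=\langle\nu_j,\kk_{\nu_l}\rangle_x$. We choose $\nu_0,\nu_1,\dots$ successively, so that
\[
\nu_{j,0}=\tau_j,\qquad \nu_{j,1}=-a_j\tau_j,\qquad
\varphi_{jl}^{(i)}(a_j-a_l)=\eta^{m-i}\phi_{jl}^{(i)}(0)\quad(l<j,\ 0\le i\le m).
\]
These conditions prescribe $\langle\nu_j,f\rangle_{a_j}$ for the functions $1$, $x-a_j$ and $\kk_{\nu_l}^{(i)}(x-a_l)$. The functions are analytic to the right of $a_{j-1}$. They are linearly independent, because their singularities have different locations or different orders. Hence their jets of some finite order at $a_j$ are independent. By compactness one order works for all $(\mu,\eta)$, and the solution of least norm is continuous in $(\mu,\eta)$.

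Replace $b$ by $\eta^{m-1}b$ in \eqref{multi}, and put $x_j=a_j+\eta u_j$. We have $\varphi_{jl}(a_j-a_l+\eta u)=\eta^m\phi_{jl}(u)+O(\eta^{m+1})$. So the vector field divided by $\eta^{m-1}$ converges to \eqref{pairs} as $\eta\to0$. Finally, pad all the $\nu_j$ to a common order with a small constant top moment.
\end{proof}

Fix $c_*\in\R$. Let $\cQ$ be the class of systems
\begin{equation}\label{quad}
\gamma_jx_j'=b\gamma_jx_j+\sum_{l\ne j}\big[\gamma_j\gamma_l\kk+(\gamma_jq_l+q_j\gamma_l)\kk''+c_*q_jq_l\kk''''\big](x_j-x_l),
\end{equation}
where $\gamma_j\ne0$ and all the $q_j$ have one prescribed sign. This is \eqref{multi} with $\nu_j=(\gamma_j,0,2q_j)$, except for the coefficient of $q_jq_l$.

\begin{lemma}\label{mol}
Some member of $\cQ$ carries $\cN$.
\end{lemma}

\begin{proof}
We pass from $\cM_{n+1}$ to $\cM_n$ when $n\ge1$, and from $\cM_1$ to $\cQ$ when $n=0$. Each particle $\nu$ of the given system is replaced by two particles, at $x$ and $x+hd$, with moments $h^{i-n-1}\mathfrak a_i$ and $h^{i-n-1}\mathfrak b_i$. The force on the second from the first is $h^{-2n-2-\sigma}\varphi_h(d)$, where $\varphi_h(d)=\langle\mathfrak b,\kk_{\mathfrak a}\rangle_d$.

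\emph{Step 1. A bound pair.} We find $d_0=\pm1$, and $\mathfrak a,\mathfrak b$ converging as $h\to0$, such that
\begin{gather}
\mathfrak a_i+\langle\mathfrak b,y^i\rangle_{d_0}=h^{n+1-i}\nu_i\quad(i\le n),\qquad \langle\mathfrak b,y^{n+1}\rangle_{d_0}=\nu_{n+1},\label{match}\\
\varphi_h(d_0)=0,\qquad \lim_{h\to0}\mathfrak a_0\mathfrak b_0\varphi_h'(d_0)\ne0.\label{bound}
\end{gather}

For $n\ge1$ take $d_0=1$ and $\mathfrak b=(ct,c)$, with $c=\nu_{n+1}/(t+n+1)$, and define $\mathfrak a$ by \eqref{match}. At $h=0$ we have $\mathfrak a_i=-c(t+i)$. With $T=t(t-\sigma)$,
\begin{align*}
\varphi_0(1)&=-c^2\sum_{i=0}^nA_i\big[T-i(i+\sigma)\big],\\
\varphi_0'(1)&=c^2\sum_{i=0}^nA_i(\sigma+i)\big[T-i(i+\sigma)-t-i\big].
\end{align*}
The first expression vanishes for one value $T\in(0,n(n+\sigma))$. This gives two simple real roots $t$, neither equal to $0$, $-n$ or $-n-1$. The second sum takes different values at the two roots, so it is nonzero at one of them. For small $h$ we adjust this root so that $\varphi_h(1)=0$. Note that $\mathfrak a_n\neq0$.

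For $n=0$ take $\mathfrak b=(c)$ with $cd_0=\nu_1$, and $\mathfrak a=(h\nu_0-c,0,2q)$ with $q=(c-h\nu_0)/(\sigma(\sigma+1))$. Choose $d_0$ so that $q$ has the prescribed sign. Then $\varphi_h(d)=c(c-h\nu_0)\kk(d)(d^{-2}-1)$, and \eqref{bound} holds. The second moment of the first particle is $O(h)$. So the coefficient $c_*$ enters only terms that tend to zero.

\emph{Step 2. Reduction.} Put $d=d_0+h^{n+1+\sigma}\xi$. By \eqref{match} and Taylor's formula, the two particles together act on a smooth function $f$ as $\langle\nu,f\rangle_x+o(1)$. In particular the field acting on a pair from outside converges to the field $U$ of the given system.

The equation of the first particle, and the sum of the two equations, read
\[
x'=U(x)-\frac{\varphi_h'(d_0)}{\mathfrak a_0}\,\xi+o(1),\qquad
\mathfrak b_0h^p\xi'=\langle\nu,U\rangle_x-\nu_0x'+o(1),
\]
with errors small in $C^\infty_{\rm loc}$. Substitute the first equation in the second. The $\xi$-derivative of the right-hand side tends to $\nu_0\lim\varphi_h'(d_0)/\mathfrak a_0\ne0$. So the variables $\xi$ are fast, and the reduced system is $\nu_0x'=\langle\nu,U\rangle_x$. Lemma \ref{red} applies. The new system lies in the closure of the required class, which is enough.
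\end{proof}

\subsection{An expanding triangle with a degenerate stagnation point}
\begin{lemma}\label{base}
There is a sequence of three-vortex configurations $z=(z_1,z_2,z_3)$ with $F(z)=\lambda z$, $\lambda=\kappa+i\omega$, and a sequence of zeros $z_*$ of $\mathcal U(\zeta)=\sum_j\gamma_jK(\zeta-z_j)-\lambda\zeta$, such that
\begin{equation}\label{lin}
D\mathcal U(z_*)(x+iy)=b_n(x+iy)+i(\beta x-\varrho y).
\end{equation}
The numbers $b_n\ne0$ have one sign and tend to zero. All other quantities converge. In the limit the four points are distinct, the $\gamma_j$ and $\gamma_1+\gamma_3$ are nonzero, $\varrho=2\kappa>0$, and $\beta^2>(p+1)\varrho^2$.
\end{lemma}

\begin{proof}
Take circulations $1,\epsilon,-\epsilon a$ at $0,e^{i\phi},Re^{-i\phi}$, with $\epsilon<0$ small. Relative to the first vortex,
\[
\mathcal U(\zeta)=K(\zeta)+\sum_{j=2,3}\gamma_j\big[K(\zeta-z_j)+K(z_j)\big]-\lambda\zeta .
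\]
The triangle is self-similar if $\mathcal U$, with its singular term omitted, vanishes at $z_2$ and $z_3$. Put
\[
g(\theta)=\re\big(e^{-i\theta}[K(e^{i\theta}-1)+K(1)]\big)=\sin\theta\,\big(1-|2\sin(\theta/2)|^{-p}\big).
\]
This odd function is negative on $(0,\pi/3)$ and positive on $(\pi/3,\pi)$.

Let $\phi$ range in a compact interval $[\phi_0,\phi_1]\subset(\pi/6,\pi/2)$. The angular equations are $\omega=1+O(\epsilon)$ and $\omega=R^{-p}+O(\epsilon)$. At $R=1$ the radial equations are $\kappa/\epsilon=-ag(2\phi)$ and $\kappa/\epsilon=-g(2\phi)$. By the implicit function theorem there is a solution with $\omega,R,a=1+O(\epsilon)$ and $\kappa=-\epsilon(g(2\phi)+O(\epsilon))>0$.

For $|\theta|\le\phi-\delta$, with $\delta>0$ fixed, the angular component of $\mathcal U$ vanishes simply on a curve $\zeta=(1+O(\epsilon))e^{i\theta}$. On this curve the radial component is $\epsilon(f(\theta,\phi)+O(\epsilon))$, where
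\[
f(\theta,\phi)=g(2\phi)-g(\phi-\theta)-g(\phi+\theta).
\]
The function $f$ tends to $+\infty$ as $\theta\to\pm\phi$. It is positive for $\phi=\pi/6$. For $\phi=\pi/2$ it equals
\[
\cos\theta\,\big[(2-2\sin\theta)^{-p/2}+(2+2\sin\theta)^{-p/2}-2\big],
\]
which has a simple zero in $(0,\pi/2)$. Choose $\phi_0$ near $\pi/6$ and $\phi_1$ near $\pi/2$, then $\delta$ small, and then $\epsilon$ small. The radial component now has a simple zero at $\phi_1$, no zero at $\phi_0$, and never a zero at $|\theta|=\phi-\delta$.

Follow the simple zero as $\phi$ decreases from $\phi_1$. It cannot be continued to $\phi_0$. So there is a sequence of nondegenerate zeros of $\mathcal U$ converging to a degenerate one. The trace of $D\mathcal U$ is $-2\kappa$. Hence along the sequence $D\mathcal U$ has a real eigenvalue $b_n\to0$, which we may take to be of one sign, and $D\mathcal U-b_n$ has rank one. A rotation makes its range the imaginary axis, which gives \eqref{lin}. The norm of $D\mathcal U$ is $p+O(\epsilon)$, while $\varrho=O(\epsilon)$, so $|\beta|/\varrho$ is large. Finally, move the centre of vorticity to the origin.
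\end{proof}

Modulo rotations, such a triangle is an equilibrium of $z'=F(z)-\kappa z$. Let $\mathbb B$ be the linearization on the five-dimensional quotient.

\begin{lemma}\label{spec}
The eigenvalues of $\mathbb B$ are $-\lambda,-\bar\lambda,-2\kappa,-p\kappa,(p-2)\kappa$. The last one has the left eigenvector $dH\neq0$, where $H=\sum_{j<l}\gamma_j\gamma_lG(z_j-z_l)$.
\end{lemma}

\begin{proof}
Along $z'=F(z)-\lambda z$, the quantities $\Pi=\sum\gamma_jz_j$, $I=\sum\gamma_j|z_j|^2$ and $H$ satisfy
\begin{equation}\label{cons}
\Pi'=-\lambda\Pi,\qquad I'=-2\kappa I,\qquad H'=\kappa\sum_{j<l}\gamma_j\gamma_l|z_j-z_l|^{2-p}.
\end{equation}
For $p>2$ the last expression is $(p-2)\kappa H$. For $p=2$ it is a constant, which vanishes because there is an equilibrium. So $d\Pi$, $dI$, $dH$ account for the eigenvalues $-\lambda,-\bar\lambda,-2\kappa,(p-2)\kappa$.

These four real covectors are independent. Indeed, $dI$ is independent of $d\Pi$ because the points are distinct. If $dH$ depended on $d\Pi$ and $dI$, then $F(z)$ would be a rigid motion, contrary to $\kappa\ne0$. Their common kernel is $\C z$. There the linearization is $az\mapsto-p\lambda(\re a)z$, with eigenvalues $0$, for rotations, and $-p\kappa$.
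\end{proof}

\subsection{Return to point vortices}
For $\alpha>0$, let $\mathcal X$ be the space of continuous functions on $[\tau_0,\infty)$ with finite norm $\sup e^{\alpha\tau}|\xi(\tau)|$.

\begin{lemma}\label{ode}
There are nonzero circulations $\gamma_j(\mu)$, a family $Y\in\cN$, a constant $c>0$ and $C^{r+1}$ embeddings $\iota_\mu$ conjugating $cY_\mu$ to \eqref{sim} modulo rotations.

Moreover, near the invariant manifold, \eqref{sim} can be written as $w'=\mathbb F(w)$ in smooth coordinates, one of which is the angle of rotation, with the following property. For some matrix $\mathbb A$ and some $\alpha\in(0,1/p)$, the operator $d/d\tau-\mathbb A$ has a right inverse $\mathcal R$ on $\mathcal X$, with norm independent of $\tau_0$, and
\begin{equation}\label{gap}
\|\mathcal R\|\,\sup|D\mathbb F-\mathbb A|\le1/2.
\end{equation}
\end{lemma}

\begin{proof}
Multiplying the circulations by a positive constant and rescaling $\tau$, we may work with $Z'=F(Z)-\kappa Z$ for any $\kappa>0$.

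\emph{Step 1. Weak vortices near $z_*$.} Take the $n$-th triangle of Lemma \ref{base}, and add vortices with circulations $\delta^p\gamma_i$ at $z_*+\delta\zeta_i$. Rotate the frame so that $\arg(z_2-z_1)$ is constant, and write $\delta^{3/2}\hat y$ for the displacement of the triangle. The weak vortices act on the triangle with size $O(\delta^p)$, and $p\ge2$. So, as $\delta\to0$, the system converges in $C^\infty_{\rm loc}$ to $\hat y'=\mathbb B\hat y$ together with
\begin{equation}\label{linfield}
\zeta_i'=b_n\zeta_i+i(\beta\re\zeta_i-\varrho\im\zeta_i)+\sum_{l\ne i}\gamma_lK(\zeta_i-\zeta_l).
\end{equation}
The angular velocity of the frame tends to $\omega$. For $p>2$, the matrix $\mathbb B$ is hyperbolic by Lemma \ref{spec}.

For $p=2$, change the second circulation of the triangle by $O(\delta^2)$, so that $\sum_{j<l}\gamma_j\gamma_l=0$ for the whole configuration. By \eqref{cons}, the total energy $H$ is then conserved. For a suitable constant, $\delta^{-3/2}(H-\mathrm{const})$ converges to $dH(\hat y)$. We restrict to its zero set. This is a graph over $\ker dH$, where $\mathbb B$ is hyperbolic.

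We will take $\delta=\delta_n$ so small that the errors of this step are negligible below.

\emph{Step 2. Triples.} Let $e=1+i\beta/\varrho$, which spans the kernel of the second term in \eqref{linfield}. Fix $b$ with the sign of $b_n$, and define $h\to0$ by $b_n=h^{p+2}b$. Given $\hat\gamma_j\ne0$ and $\ell_j>0$, we group the weak vortices in triples. Dropping the index $j$, a triple has circulations
\[
(h\ell)^p\,(g,\ \Gamma-2g,\ g),\qquad \Gamma=\frac{h^2\hat\gamma}{\ell^p},\qquad g=\frac{\beta+\Gamma}{2-2^{-\sigma}},
\]
and positions
\[
\zeta_0=xe+ih\eta,\qquad \zeta_\pm=\zeta_0\pm h\ell+h^{p+2}(D\pm E).
\]
Here $x,\eta\in\R$, $D=D_1+iD_2$ and $E=E_1+iE_2$. By the choice of $g$, an isolated triple with $\eta=D=E=0$ is an equilibrium when $b_n=0$.

The linearization at this equilibrium is
\[
\delta x'=L\,\delta y,\qquad \delta y'=(\beta+\sigma L)\delta x-\varrho\,\delta y,
\]
where $(Lv)_i=-\sum_l\gamma_l|\zeta_i-\zeta_l|^{-p}(v_i-v_l)$. In the order $(-,0,+)$,
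\[
L(1,1,1)=0,\quad L(-1,0,1)=\beta(-1,0,1),\quad L(1,0,1)=2g(1,1,1)-\Gamma(1,0,1).
\]
By Taylor's formula, the term $b_n\zeta$ and the other triples act on the $j$-th triple by the field $h^{p+2}(\mathcal V_j+o(1))$, where
\[
\mathcal V_j(\zeta)=b\zeta+\sum_{l\ne j}(\hat\gamma_l+Q_l\partial_1^2)K(\zeta-x_le),\qquad Q_l=g_l\ell_l^{p+2}.
\]
This field varies by $O(h^{p+3})$ across the triple. The quadratic remainder in the internal interaction is $O(h^{2p+3})$. Therefore, with $\mathcal V$ evaluated at $xe$,
\begin{equation}\label{fast}
\begin{gathered}
x'=h^{p+2}\big(2gD_2+\re\mathcal V+o(1)\big),\\
\eta'=-\varrho\eta+o(1),\qquad D_2'=\beta D_1-\varrho D_2+o(1),\\
E_1'=\beta E_2+o(1),\qquad E_2'=p\beta E_1-\varrho E_2+o(1).
\end{gathered}
\end{equation}

For $D_1$ we use an exact identity. Summing over the triple,
\[
\sum\gamma_i\re\zeta_i=h^{p+2}\hat\gamma x+2g\ell^ph^{2p+2}D_1.
\]
The internal interactions and the second term of \eqref{linfield} do not contribute to the derivative of this sum. So the derivative equals $h^{2p+4}\big[(\hat\gamma+Q\partial_1^2)\re\mathcal V+o(1)\big]$. Using the equation for $x$, we get
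\begin{equation}\label{mid}
2g\ell^pD_1'=h^2\big(Q\partial_1^2\re\mathcal V-2g\hat\gamma D_2+o(1)\big).
\end{equation}
All errors are small in $C^\infty_{\rm loc}$.

\emph{Step 3. Two reductions.} The variables $\hat y,\eta,E,D_2$ are fast and hyperbolic, since the determinant of the $E$ block is $-p\beta^2<0$. Their equilibrium has $D_2=\beta D_1/\varrho$. After they are eliminated, $D_1$ is fast relative to $x$, with eigenvalue $-\hat\gamma\beta/(\varrho\ell^p)\ne0$ in the time $h^2\tau$. The final reduced system is
\[
\hat\gamma_jx_j'=(\hat\gamma_j+Q_j\partial_1^2)\re\mathcal V_j(x_je),
\]
with $\beta,\varrho,g$ replaced by their limits.

By oddness and homogeneity, $(\partial_1^{2i}\re K)(xe)=c_i\kk^{(2i)}(x)$ for $i=0,1,2$. Since $\re K(x+iy)=-y(x^2+y^2)^{-p/2}$, we find $c_0\ne0$. Also $c_1$ is a nonzero multiple of $p+1-\beta^2/\varrho^2$, so $c_1\neq0$. With $\gamma_j=c_0\hat\gamma_j$ and $q_j=c_1Q_j$, the reduced system is \eqref{quad} with $c_*=c_0c_2/c_1^2$. The $\gamma_j$ are arbitrary, and the $q_j$ are arbitrary numbers with the sign of $c_1\beta$. Lemmas \ref{mol} and \ref{red} give the first assertion for large $n$.

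\emph{Step 4. The right inverse.} Use the coordinates $x,D,E,\eta$, all five components of $\hat y$, and the angle of rotation. By \eqref{fast} and \eqref{mid}, the Jacobian converges to a constant matrix $\mathbb A$ as $n\to\infty$, uniformly on a fixed compact set containing the invariant manifolds in its interior. The Jacobian does not depend on the angle.

Choose $\alpha\in(0,\lim\kappa)$ such that no eigenvalue of $\mathbb A$ has real part $-\alpha$. Let $\Pi_\pm$ be the spectral projections for real parts above and below $-\alpha$, and put
\[
\mathcal Rf(\tau)=\int_{\tau_0}^\tau e^{(\tau-\tau')\mathbb A}\Pi_-f\,d\tau'-\int_\tau^\infty e^{(\tau-\tau')\mathbb A}\Pi_+f\,d\tau'.
\]
Then \eqref{gap} holds for large $n$. Rescaling $\kappa$ to $1/p$ completes the proof.
\end{proof}

\section{Construction of global classical solutions for the gSQG equation}\label{S3}

Fix $\mu$ and the data of Lemma \ref{ode}. Let $\partial_\phi=y_1\partial_2-y_2\partial_1$. Define smooth radial functions $w\ge0$ and $\Omega$, and an operator $\cA$, by
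\[
\nabla\Theta=-w\,y,\qquad \nabla(G*\Theta)=-\Omega\,y,\qquad \cA\xi=\Omega\xi-G*(w\xi).
\]
We write $\langle\cdot,\cdot\rangle_w$ and $\|\cdot\|_w$ for the scalar product and norm of $L^2(w\,dy)$. The properties of $\cA$ are collected in Lemma \ref{arn}.

\subsection{Approximation to all orders}
Let $\mathcal O=\{X:|X|>R_0,\ \min_{j\neq l}|X_j-X_l|>c_0|X|\}$, with $R_0$ large and $c_0$ small. Let $S^m$ be the class of smooth functions of $(X,y)\in\mathcal O\times\overline{B_3}$ with
\[
|\partial_X^i\partial_y^ka|\le C_{ik}|X|^{m-|i|}.
\]
Thus $F\in S^{1-p}$. Take $W\in F+S^{-p}$ independent of $y$, and $\chi_j\in S^{-p}$ supported in $|y|\le5/2$. Let $\Phi_j(X,\cdot)$ be the time-one map of $\nabla_y^\perp\chi_j$. It preserves area, and $\Phi_j-\mathrm{id}\in S^{-p}$. For a solution of $\dot X=W(X)$ we set
\begin{equation}\label{app}
\vartheta^a=\sum_j\vartheta_j^a,\qquad \vartheta_j^a(x,t)=\gamma_j\Theta(y)\quad\text{where }x=X_j+\Phi_j(X,y).
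\end{equation}
In the coordinate $y$, the flow of $\bv[\vartheta^a]$ is $\dot y=\nabla^\perp h_j$, with
\[
h_j=\sum_l\gamma_l\int G\big(X_j-X_l+\Phi_j(y)-\Phi_l(y')\big)\Theta(y')\,dy'-\ell_{W_j}(\Phi_j(y))-g_j(y).
\]
Here $\ell_{W_j}$ is the linear function with $\nabla^\perp\ell_{W_j}=W_j$, and $\nabla^\perp g_j=(D_y\Phi_j)^{-1}(W\cdot\partial_X)\Phi_j$. We consider $h_j$ modulo functions of $X$, and write $\bar h_j$ for its angular mean.

\begin{lemma}\label{formal}
We have $h_j\in\gamma_jG*\Theta+S^{-p}$. One can choose $W$ and the $\chi_j$ so that $h_j-\bar h_j\in S^{-\infty}$ on $|y|\le2$.
\end{lemma}

\begin{proof}
The term $l=j$ is $\gamma_j(G*(\Theta\circ\Phi_j^{-1}))\circ\Phi_j$. It has the required expansion because convolution with $G$ is locally bounded on compactly supported $C^k$ functions. The other terms of the sum equal $\ell_{F_j}(y)$ modulo $S^{-p}$, and $g_j\in S^{-2p}$. This proves the first assertion.

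Suppose that $h_j-\bar h_j\in S^{-m}$ on $|y|\le2$, with $m\ge p$. Add $\chi_j',W_j'\in S^{-m}$ to $\chi_j,W_j$. The change in the term $l=j$ is
\[
\gamma_j\big[\nabla^\perp\chi_j'\cdot\nabla(G*\Theta)-G*(\nabla^\perp\chi_j'\cdot\nabla\Theta)\big]=-\gamma_j\cA\partial_\phi\chi_j'
\]
modulo $S^{-m-p}$. Apart from $-\ell_{W_j'}(y)$, every other change contains an additional factor in $S^{1-p}\subset S^{-1}$. Hence $h_j$ changes by
\[
-\gamma_j\cA\partial_\phi\chi_j'-\ell_{W_j'}\quad\text{modulo }S^{-m-1}.
\]
By Lemma \ref{arn}(iii), we can make this cancel $h_j-\bar h_j$ on $\overline{B_2}$, using linear operators that are continuous on $C^\infty$. Note that $\partial_\phi$ is invertible on smooth functions with zero angular mean. We extend $\chi_j'$ beyond $\overline{B_2}$ by a fixed continuous linear extension operator. Starting from $\chi_j=0$ and $W=F$, we iterate, and sum the corrections asymptotically by Borel's lemma.
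\end{proof}

\subsection{Motion of the centres}
\begin{lemma}\label{centre}
For large $t_0$ and each $m\in M$ there is a solution $X^m$ of $\dot X=W(X)$ on $[t_0,\infty)$ which satisfies (c). It depends continuously on $m$, locally uniformly in $t$.
\end{lemma}

\begin{proof}
In the coordinates of Lemma \ref{ode} the equation reads $w'=\mathbb F(w)+\mathcal E(\tau,w)$. Since $W-F\in S^{-p}$, we have $\mathcal E=O(e^{-\tau/p})$ in $C^1$. Let $w^m$ be the orbit of $\mathbb F$ which starts at $\iota(m)$, with angle zero, at time $\tau_0=\log t_0$. By \eqref{gap} and $\alpha<1/p$, the map
\[
\xi\mapsto\mathcal R\big[\mathbb F(w^m+\xi)-\mathbb F(w^m)-\mathbb A\xi+\mathcal E(\tau,w^m+\xi)\big]
\]
is a contraction of the unit ball of $\mathcal X$ when $\tau_0$ is large. Its fixed point gives $X^m$. If $m_n\to m$, the fixed points are locally precompact. By dominated convergence, any limit is the fixed point for $m$.
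\end{proof}

In the rest of this section, constants are independent of $m$, of $t_0$, and of the terminal time $T$. The notation $O(t^{-\infty})$ means decay faster than every power of $t$, in every $C^k$ norm. The letter $\Lambda$ denotes exponents which may increase from line to line.

Let $\mathcal D_j(t)=X_j+\Phi_j(B_2)$, and define $\Omega_j$ by $\nabla\bar h_j=-\Omega_j\,y$. Let $\bv_j$ be the divergence-free field on $\mathcal D_j$ whose flow, in the coordinate $y$, is generated by $\Omega_j\partial_\phi$. It transports $\vartheta_j^a$ exactly, and $\bv[\vartheta^a]-\bv_j=O(t^{-\infty})$ on $\mathcal D_j$. Since $|X|\sim t^{1/p}$, the functions
\begin{equation}\label{small}
\Phi_j-\mathrm{id},\qquad \partial_t\Phi_j,\qquad \Omega_j-\gamma_j\Omega,\qquad \partial_t\Omega_j
\end{equation}
are $O(1/t)$ in every $C^k$ norm.

\subsection{The linearized equation}
\begin{lemma}\label{linear}
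Let $\eta=\sum\eta_j$, where the smooth functions $\eta_j,f_j$ are compactly supported in $\mathcal D_j$ and
\[
\partial_t\eta_j+\bv_j\cdot\nabla\eta_j+\bv[\eta]\cdot\nabla\vartheta_j^a=f_j.
\]
If $t_0$ is large, then for $t_0\le t\le T$
\[
\|\eta(t)\|_{L^2}\lesssim T^\Lambda\|\eta(T)\|_{H^1}+\sup_{t\le t'\le T}t'^\Lambda\sum_j\|f_j(t')\|_{H^1}.
\]
\end{lemma}

\begin{proof}
Work in the coordinates $y$. Let $\mathcal G_{jl}$ have kernel $G(X_j-X_l+\Phi_j(y)-\Phi_l(y'))$, and put $\psi_j=\sum_l\mathcal G_{jl}\eta_l$. The equation becomes
\[
(\partial_t+\Omega_j\partial_\phi)\eta_j=\gamma_jw\,\partial_\phi\psi_j+f_j.
\]
Thus $\eta_j=a_j+w\xi_j$, where
\[
(\partial_t+\Omega_j\partial_\phi)a_j=f_j,\quad a_j(T)=\eta_j(T),\qquad
(\partial_t+\Omega_j\partial_\phi)\xi_j=\gamma_j\partial_\phi\psi_j,\quad\xi_j(T)=0.
\]
The flow of $\Omega_j\partial_\phi$ has derivative $O(t')$ between the times $t$ and $t'$. So $\|a_j\|_{H^1}$ obeys the asserted bound.

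The function $\xi_j$ has zero angular mean. With $\cA_j\xi=\gamma_j^{-1}\Omega_j\xi-\mathcal G_{jj}(w\xi)$, it satisfies
\[
\partial_t\xi_j+\gamma_j\partial_\phi\cA_j\xi_j=\tilde f_j:=\gamma_j\partial_\phi\Big(\sum_{l\ne j}\mathcal G_{jl}(w\xi_l)+\sum_l\mathcal G_{jl}a_l\Big).
\]
For $l\ne j$, the mixed derivative $\nabla_y\nabla_{y'}$ of the kernel is $O(|X|^{-p})=O(1/t)$, and $\int w\xi_l=0$. Hence
\[
\|\tilde f_j\|_w\lesssim\sum_l\big(t^{-1}\|\xi_l\|_w+\|a_l\|_{H^1}\big).
\]

The operator $\cA_j$ is self-adjoint on $L^2(w\,dy)$. By \eqref{small}, the kernels of $\mathcal G_{jj}-G*$ and $\partial_t\mathcal G_{jj}$ are $O(t^{-1}|y-y'|^{2-p})$. So $\cA_j-\cA$ and $\partial_t\cA_j$ have norm $O(1/t)$. By Lemma \ref{arn}(ii), the quantity
\[
\mathsf E=\sum_j\Big(\langle\cA_j\xi_j,\xi_j\rangle_w+\langle\xi_j,y_1\rangle_w^2+\langle\xi_j,y_2\rangle_w^2\Big)
\]
is comparable to $\sum\|\xi_j\|_w^2$.

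Since $\partial_\phi$ is skew, $\langle\cA_j\xi_j,\partial_\phi\cA_j\xi_j\rangle_w=0$. Since $\cA y_1=\cA y_2=0$,
\[
\langle\partial_\phi\cA_j\xi_j,y_i\rangle_w=-\langle\xi_j,\cA_j\partial_\phi y_i\rangle_w=O(t^{-1})\|\xi_j\|_w.
\]
Therefore $|\mathsf E'|\lesssim t^{-1}\mathsf E+\mathsf E^{1/2}\sum\|a_l\|_{H^1}$. Gronwall's inequality, with $\mathsf E(T)=0$, loses only a fixed power of time.
\end{proof}

\subsection{Estimates for the derivatives}
Let $\vartheta^\flat=\vartheta^a+O(t^{-\infty})$ be smooth, and put $R=\partial_t\vartheta^\flat+\bv[\vartheta^\flat]\cdot\nabla\vartheta^\flat$. Let $\vartheta$ be a smooth solution of \eqref{eq} on $[t_1,T]$, with $t_1\ge t_0$. Suppose that both functions are compactly supported in $\bigcup\mathcal D_j$. An index $j$ denotes restriction to $\mathcal D_j$. The difference $\eta=\vartheta-\vartheta^\flat$ satisfies
\begin{equation}\label{diff}
(\partial_t+\bv_j\cdot\nabla)\eta_j=-R_j-(\bv[\vartheta^\flat]-\bv_j)\cdot\nabla\eta_j-\bv[\eta]\cdot\nabla\vartheta_j.
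\end{equation}

Integrate $\Omega_j$ in time from $t_0$, and cut off the resulting angle radially between $|y|=2$ and $|y|=3$. Compose this rotation with $X_j+\Phi_j$. We obtain area-preserving diffeomorphisms $\mathcal Y_j(t)$ of $\R^2$ which follow the flow of $\bv_j$ in $\mathcal D_j$. All derivatives of $\mathcal Y_j$ and of its inverse grow at most polynomially in $t$. Put
\[
\mathsf N_k^2=\sum_j\|\eta_j\circ\mathcal Y_j\|_{H^k}^2.
\]
Then $\mathsf N_k$ and $\|\eta\|_{H^k}$ are comparable up to a power of $t$.

\begin{lemma}\label{high}
For $k\ge7$ there is $\Lambda_k$ such that
\[
\Big|\frac d{dt}\mathsf N_k^2\Big|\lesssim\big(t^{-1}+t^{\Lambda_k}\|\eta\|_{H^{k-1}}\big)\mathsf N_k^2+t^{\Lambda_k}\big(\|\eta\|_{L^2}^2+\|R\|_{H^k}^2\big).
\]
\end{lemma}

\begin{proof}
Let $\mathcal Z$ be the push-forward by $\mathcal Y_j$ of a derivative of order at most $k$, and put $\zeta=\mathcal Z\eta_j$. The operator $\mathcal Z$ commutes with $\partial_t+\bv_j\cdot\nabla$. We apply it to \eqref{diff} and pair with $\zeta$. Terms $U\cdot\nabla\zeta$ with $\operatorname{div}U=0$ do not contribute. We claim that all other terms are bounded by
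\begin{equation}\label{claim}
Ct^\Lambda\Big(\|R\|_{H^k}+\|\eta\|_{H^{k-s}}+\big(\|\eta\|_{H^{k-1}}+O(t^{-\infty})\big)\|\eta\|_{H^k}\Big)\|\eta\|_{H^k}.
\end{equation}
This is clear for $R_j$ and for the terms containing $\bv[\vartheta^\flat]-\bv_j$ or $\bv[\eta-\eta_j]$. Indeed, all $C^k$ norms of these fields on $\mathcal D_j$ are $O(t^{-\infty})$ and $O(\|\eta\|_{L^2})$, respectively.

On $\mathcal D_j$ we have $\bv[\eta_j]=\mathcal T\eta_j$, where $\mathcal T$ is obtained by cutting off $G$ radially outside $B_{10}$. It is a skew-adjoint Fourier multiplier with a smooth symbol of order $1-2s$. By Leibniz's rule, $\mathcal Z(\mathcal T\eta_j\cdot\nabla\vartheta_j)$ is the sum of
\[
\nabla\vartheta_j\cdot\mathcal T\zeta,\qquad \mathcal T\eta_j\cdot\nabla\zeta,\qquad \nabla\vartheta_j\cdot[\mathcal Z,\mathcal T]\eta_j,
\]
and of products with polynomially bounded coefficients. In each product one factor is $\partial^a\mathcal T\eta_j$ with $|a|\le k-1$. The other is either a derivative of $\vartheta_j^\flat$, or $\partial^b\eta_j$ with $|b|\le k$ and $|a|+|b|\le k+1$.

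The commutator $[\mathcal Z,\mathcal T]$ has order $k-2s$, so it and the products with $\vartheta_j^\flat$ obey \eqref{claim}. In the remaining products, put the first factor in $L^\infty$ if $|a|\le k-4$. Otherwise $|b|\le4$, and we put the second factor in $L^\infty$. In both cases the $L^\infty$ norm is controlled by $\|\eta\|_{H^{k-1}}$.

Finally, by skew-adjointness,
\[
2\langle\nabla\vartheta_j\cdot\mathcal T\zeta,\zeta\rangle=\sum_{i=1,2}\langle[\partial_i\vartheta_j,\mathcal T_i]\zeta,\zeta\rangle.
\]
The commutator with $\partial_i\vartheta_j^\flat$ has order $-2s$. The commutator with $\partial_i\eta_j$ has norm $O(\|\eta\|_{H^4})$ on $L^2$, because the symbol of $\mathcal T$ is Lipschitz. This proves \eqref{claim}. Interpolation and Young's inequality give
\[
t^\Lambda\|\eta\|_{H^{k-s}}\|\eta\|_{H^k}\lesssim t^{-1}\mathsf N_k^2+t^{\Lambda_k}\|\eta\|_{L^2}^2,
\]
and the term with $R$ is treated by Young's inequality.
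\end{proof}

\begin{lemma}\label{stab}
There is $\Lambda_*$ with the following property. If $t_0$ is large and $\|\eta\|_{H^7}\le t^{-\Lambda_*-1}$ on $[t_1,T]$, then on this interval
\[
\|\eta(t)\|_{H^7}\lesssim T^{\Lambda_*}\|\eta(T)\|_{H^7}+\sup_{t\le t'\le T}t'^{\Lambda_*}\|R(t')\|_{H^7}.
\]
\end{lemma}

\begin{proof}
Equation \eqref{diff} has the form in Lemma \ref{linear}, with
\[
\|f_j\|_{H^1}\lesssim\|R\|_{H^7}+\big(\|\eta\|_{H^7}+O(t^{-\infty})\big)\|\eta\|_{H^7}.
\]
If $\Lambda_*\ge\Lambda_7$, the coefficient of $\mathsf N_7^2$ in Lemma \ref{high} is $O(1/t)$. Gronwall's inequality and Lemma \ref{linear} then give, with $\Lambda$ independent of $\Lambda_*$,
\[
\|\eta(t)\|_{H^7}\lesssim T^\Lambda\|\eta(T)\|_{H^7}+\sup_{t\le t'\le T}t'^\Lambda\big(\|R\|_{H^7}+t'^{-\Lambda_*-1}\|\eta\|_{H^7}\big)(t').
\]
Take $\Lambda_*\ge\Lambda$. After taking the supremum over $[t,T]$, the last term is absorbed for large $t_0$.
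\end{proof}

\subsection{Passage to the limit}

\noindent{\bf Proof of Theorem \ref{thm2}:}
Let $\cN$ be the $\varepsilon$-neighbourhood of $V$, and apply Lemma \ref{ode}. Fix $\mu$ and $m$, and let $\vartheta^a$ be given by \eqref{app} and Lemma \ref{centre}.

Solve \eqref{eq} backwards from $\vartheta(T)=\vartheta^a(T)$. Smooth compactly supported data have a smooth local solution, which continues as long as its $H^7$ norm is bounded; see \cite{MB,CMT}, and \cite{CCCGW} for $s<1/2$. We take $\vartheta^\flat=\vartheta^a$, so that $R=O(t^{-\infty})$.

Suppose that on $[t_1,T]$ we have $\|\eta\|_{H^7}\le t^{-\Lambda_*-1}$ and that the supports lie in $|y|\le3/2$. By Lemma \ref{stab}, $\|\eta\|_{H^7}$ decays faster than every power of $t$. Then so does $\bv[\vartheta]-\bv_j$ on $\mathcal D_j$, and hence so does $d|y|/dt$ along particle paths. For large $t_0$ both assumptions are strictly improved. Thus the solution exists on $[t_0,T]$.

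By Lemma \ref{high} and induction on $k$, we have $\eta=O(t^{-\infty})$, uniformly in $T$. Letting $T\to\infty$ along a subsequence, we obtain a smooth solution
\[
\vartheta^m=\vartheta^a+O(t^{-\infty})\qquad\text{on }[t_0,\infty).
\]
Property (b) follows from \eqref{small}, and (c) is Lemma \ref{centre}.

It remains to prove continuity in $m$. Two solutions with these bounds and supports coincide. To see this, take one of them as $\vartheta^\flat$, so that $R=0$, and let $T\to\infty$ in Lemma \ref{stab}. If $m_n\to m$, the approximate solutions converge locally in time by Lemma \ref{centre}. The solutions $\vartheta^{m_n}$ are locally precompact by the uniform bounds. By uniqueness, every limit is $\vartheta^m$. This proves (a).
\qed

\section{Construction of a flow that runs a counter machine}\label{S4}

Encode the counters by $n=n_02^a3^b$, where $n_0$ is a large integer prime to $6$. An instruction now either multiplies $n$ by some $\rho\in\{2,3,1/2,1/3\}$, or tests whether $d\in\{2,3\}$ divides $n$, or halts. We may assume that there is one halting instruction. Throughout a run, $n$ is an integer and $n\ge n_0$. We store $n$ as the time needed to pass a saddle-focus.

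\subsection{The network}
To each instruction other than the halting one, assign a box $\{|\xi|\le1,\ |\zeta|\le1\}\subset\R\times\C$, near which the vector field is
\begin{equation}\label{box}
\xi'=\xi,\qquad \zeta'=(-\rho+i\omega)\zeta.
\end{equation}
Each test receives one additional box. The halting instruction receives a ball containing a linear sink $q'=-q$. Place all these sets disjointly in $S^3$.

An \emph{edge} from one box to another is a thin flow tube. It joins a small disc around $\zeta=0$, in one of the faces $\xi=\pm1$, to the cylinder $|\zeta|=1$ of the target. We require that the centre of the disc be sent to a point $(0,\zeta_e)$ with $|\zeta_e-1|<\eta$, and that the $\xi$ component of the transition map be $\re(a_e\zeta)$. Any $a_e\ne0$ can be obtained, by choosing the other component to have the correct orientation and using an isotopy along the tube. We choose the points $\zeta_e$ distinct and the tubes disjoint, and the tubes meet the boxes only at their ends. Edges to the halting instruction simply enter its ball.

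Put $a(\rho,x_0)=e^{(\rho-2\pi i)x_0}(1-i\rho/2\pi)$. The data are as follows.
\begin{itemize}
\item A multiplication by $\rho$ has parameters $(\rho,2\pi)$. An edge with $a_e=a(\rho,0)$ goes from $\xi=1$ to the next instruction.
\item A test has parameters $(1,2\pi/d)$. An edge with $a_e=1$ goes from $\xi=1$ to its additional box.
\item The additional box has parameters $(1,2\pi)$. An edge with $a_e=a(1,0)$ goes from $\xi=1$ to the instruction for $d\mid n$. An edge with $a_e=a(1,\log(d-1))$ goes from $\xi=-1$ to the instruction for $d\nmid n$.
\end{itemize}
Extend the field to $S^3$. By Remark \ref{rem}, after a perturbation away from the network, we obtain an admissible field $V_0$.

\subsection{Tuning}
For $Y$ near $V_0$ in $C^4$, define a finite-dimensional vector $\mathsf D(Y)$ as follows. For each saddle-focus, normalize the unstable eigenvalue to one, and record the deviation of $(\rho,\omega)$ from its value for $V_0$. For each edge ending at a box, record the signed distance, in the entry cylinder, from the unstable branch of the source to the local stable manifold of the target. The map $\mathsf D$ is continuous.

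These quantities can be varied independently by changing $V_0$ near the saddle-foci and inside the tubes, keeping the form \eqref{box} near each zero. So there is a smooth family $V_\mu$, with $\mu$ in a small ball, such that $\mathsf D(V_\mu)=\mu$. It is admissible, with $g_1=d\xi^2+\re d\zeta^2$ at the saddle-foci.

\begin{lemma}\label{tune}
There are realized vector fields $Y$, arbitrarily $C^4$-close to $V_0$, with $\mathsf D(Y)=0$.
\end{lemma}

\begin{proof}
Take $Y_\mu$ from Theorem \ref{thm2}, with $r=4$. The continuous map $\mu\mapsto\mathsf D(Y_\mu)$ is uniformly as close to the identity as we wish. By Brouwer's theorem it has a zero, and this zero is as close to $\mu=0$ as we wish.
\end{proof}

For such a field, use coordinates in each box, $C^4$-close to the original ones, in which the invariant manifolds are $\xi=0$ and $\zeta=0$ and the linear part is a multiple of \eqref{box}. The boxes and their faces are now understood in these coordinates.

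\begin{lemma}\label{pass}
Let $Y$ in Lemma \ref{tune} be close enough to $V_0$, and let $x$ be large enough. Suppose that an orbit starts in a box at $\xi=\pm e^{-x}$, $|\zeta-1|<2\eta$, and that an edge $e$ leads from the face $\xi=\pm1$ to another box. Then the orbit follows this edge, and enters the target with $|\zeta-1|<2\eta$ and
\begin{equation}\label{step}
\xi=e^{-\rho x}\big(\re(a_ee^{i\omega x})+O(\eta)\big).
\end{equation}
The implied constant is independent of $\eta$.
\end{lemma}

\begin{proof}
Divide $Y$ by a positive function close to one, so that $\xi'=\xi$ in the box. Since $\mathsf D(Y)=0$, the other equation is
\[
\zeta'=(-\rho+i\omega)\zeta+E(\xi,\zeta)\zeta,
\]
where the real-linear map $E$ vanishes at the origin and is small in $C^1$. We may assume $|E|\le\eta(|\xi|+|\zeta|)$.

The passage takes time $x$, and $\int(|\xi|+|\zeta|)\,d\tau=O(1)$ along it. The linear flow of $\zeta$ is conformal. Hence the orbit exits with $\zeta=e^{(-\rho+i\omega)x}(1+O(\eta))$. The transition map sends $\zeta=0$ exactly into $\xi=0$, again because $\mathsf D(Y)=0$. It is $C^2$, and is $C^1$-close to the original transition map. The conclusion follows for large $x$.
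\end{proof}

\subsection{The simulation}

\noindent{\bf Proof of Theorem \ref{thm1}:}
Fix a small $\varepsilon$ and put $\eta=\varepsilon^2$. Then choose $Y$ by Lemma \ref{tune}, and finally take $n_0$ large. We say that an orbit \emph{reaches an instruction with value $n$} if it is in the corresponding box with $|\zeta-1|<2\eta$ and $\xi=e^{-x}$, $|x-n|<\varepsilon$.

Consider an edge with $\omega=2\pi$ and $a_e=a(\rho,x_0)$. If $x=n+x_0+u$ with $n$ an integer, then \eqref{step} gives
\begin{equation}\label{round}
\xi=e^{-\rho n}e^{-\rho u}\Big(\cos2\pi u+\frac{\rho}{2\pi}\sin2\pi u+O(\eta)\Big)=e^{-\rho n}\big(1+O(u^2+\eta)\big).
\end{equation}
So the edge multiplies by $\rho$ and squares the error. In particular, after a multiplication, the orbit reaches the next instruction with value $\rho n$, the error being $O(\varepsilon^2)<\varepsilon$.

After the first box of a test, \eqref{step} gives $\xi=e^{-n}(\cos(2\pi n/d)+O(\varepsilon))$. The cosine equals $1$ if $d\mid n$, and $-1/(d-1)$ otherwise. In the first case the orbit leaves the additional box through $\xi=1$, with $x=n+O(\varepsilon)$. In the second it leaves through $\xi=-1$, with $x=n+\log(d-1)+O(\varepsilon)$. By \eqref{round}, in both cases it reaches the correct instruction with value $n$.

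Let $U_q$ be the interiors of the boxes of the instructions and of the halting ball. We may assume that the first instruction is not the halting one. Let $U$ be a small ball in its box, centred on $\xi=0$ and contained in $|\zeta-1|<2\eta$, and let $\xi$ be the coordinate above. For large $n_0$, all the sets $U(a,b)$ are nonempty. Induction on the steps of the machine proves (i).

If the machine halts, the orbit converges to the sink $m_{\rm halt}$. Its image under $\iota$ is an equilibrium of \eqref{sim} modulo rotations, and (ii) follows from (c).

If the machine does not halt, the orbit never enters $U_{\rm halt}$. It crosses infinitely often both the entry regions and the exit discs, which lie in disjoint compact sets, so it has no limit. Since $\iota$ is an embedding, (iii) follows from (c). The last assertion is obtained by choosing a machine whose set of halting inputs is undecidable.
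\qed

\section{Auxiliary results}\label{S5}

The first result is Fenichel's persistence theorem \cite{F1,F2}, in the two forms used above. The manifolds can be chosen to depend continuously on parameters, by using a fixed cutoff in their construction.

\begin{lemma}\label{fen}
\begin{itemize}
\item[(i)] Let $M$ be a closed invariant submanifold of a smooth vector field. Suppose that the linearized flow contracts the normal bundle at an exponential rate which is large enough in terms of $r$ and of the field on $M$. Then every $C^{r+3}$-close field has an invariant manifold which is $C^{r+1}$-close to $M$.
\item[(ii)] Let $g(x,y_0(x))=0$, and suppose that $\partial_yg(x,y_0(x))$ has no imaginary eigenvalue. Fix $k$ and a compact set of values of $x$. Every vector field sufficiently $C^{k+2}$-close to $(0,g)$ has a locally invariant graph over a neighbourhood of this set, which is $C^k$-close to $y_0$.
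\end{itemize}
\end{lemma}

The second result is a form of Arnold's coercivity; compare \cite{GS} for the Euler equation.

\begin{lemma}\label{arn}
\begin{itemize}
\item[(i)] We have $\Omega>0$ and $\cA y_1=\cA y_2=0$.
\item[(ii)] If $\xi$ has zero angular mean, then
\[
\langle\cA\xi,\xi\rangle_w+\langle\xi,y_1\rangle_w^2+\langle\xi,y_2\rangle_w^2\ge c\|\xi\|_w^2.
\]
\item[(iii)] For $f\in C^\infty(\overline{B_2})$ with zero angular mean, there are a linear function $\ell$, and $\xi\in C^\infty(\overline{B_2})$ with zero angular mean, such that $\cA\xi+\ell=f$. They depend linearly and continuously on $f$.
\end{itemize}
\end{lemma}

\begin{proof}
The identity $\partial_i(G*\Theta)=G*\partial_i\Theta$ says that $\cA y_i=0$. Differentiating it at the origin gives $\Omega(0)=\int y_1^2|y|^{-p}w\,dy>0$.

Write $G*(f(r)e^{in\phi})=e^{in\phi}\int G_n(r,r')f(r')r'\,dr'$. Up to additive constants, $G$ is a positive superposition of the Gaussians $e^{-\lambda|x|^2}$. Their angular Fourier coefficients are positive multiples, independent of $n$, of the modified Bessel functions $I_n(2\lambda rr')$. These are positive and strictly decreasing in $|n|$. Hence $G_1>G_2>\dots>0$ for $r\ne r'$. The equation $\cA y_1=0$ reads
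\[
r\Omega(r)=\int G_1(r,r')w(r')r'^2\,dr',
\]
which proves (i).

For a mode $n\neq0$, use $2|\xi(r)\xi(r')|\le|\xi(r)|^2r'/r+|\xi(r')|^2r/r'$. This gives
\[
\iint G_n(r,r')w(r)w(r')|\xi(r)\xi(r')|\,rr'\,dr\,dr'\le\int\Omega w|\xi|^2r\,dr.
\]
So $\cA\ge0$ on functions with zero angular mean. Equality in $\langle\cA\xi,\xi\rangle_w\ge0$ requires $|n|=1$ and $\xi/r$ constant, so the kernel is spanned by $y_1,y_2$. Since $\cA$ is the positive multiplier $\Omega$ minus a compact operator, (ii) follows.

For (iii), choose $\ell$ so that $f-\ell$ is orthogonal to $y_1,y_2$. By (ii), $\cA\xi=f-\ell$ has a unique solution in $L^2(w\,dy)$ with zero angular mean which is orthogonal to $y_1,y_2$. The formula $\xi=(f-\ell+G*(w\xi))/\Omega$ defines $\xi$ on $\overline{B_2}$. The function $w$ is smooth and compactly supported in $B_1$, and convolution with $G$ gains $2s$ derivatives. Iterating the formula gives smoothness and the continuous dependence on $f$.
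\end{proof}

\end{document}
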